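\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\sgn{sgn}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Zeros of Dirichlet series without an Euler product}
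\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Riemann hypothesis fails for the $L$-function of every cusp form of half-integral weight on $\Gamma_1(N)$ that is not a linear combination of unary theta series. More precisely, zeros occur with positive frequency in every strip bordering the critical line on the right. The proof compares the mean counting function with an integral over vertical limits, and it shows, for a general class of Dirichlet series, that the Riemann hypothesis forces the coefficients to be multiplicative on average. The same method gives theorems of Davenport--Heilbronn and Voronin type on the zeros of the Lerch zeta function with rational shift and irrational twist.
\end{abstract}

\maketitle

\section{Introduction}

Let $\C_\theta=\{s\in\C:\Re s>\theta\}$. We denote by $\cC$ the class of Dirichlet series $f(s)=\sum_{n\geq1}a_nn^{-s}$, $f\not\equiv0$, with the following two properties.
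\begin{enumerate}[(i)]
\item There are constants $B$ and $C$ such that $\sum_{n\leq x}|a_n|^2\leq Cx(\log x)^B$ for $x\geq2$.
\item The function $f$ extends analytically to $\C_{1/2}$. For every $\sigma>1/2$ it has polynomial growth in $\C_\sigma$, and $\sup_{T\geq1}T^{-1}\int_{-T}^T|f(\sigma+it)|^2\,dt<\infty$.
\end{enumerate}
This class contains the $L$-functions of non-principal Dirichlet characters and of newforms. It also contains many series that have a functional equation but no Euler product.

Since the work of Davenport and Heilbronn \cite{DH36}, the Riemann hypothesis has been expected to fail for series of the second kind. This has been confirmed for wide classes of series that are assembled from finitely many Euler products, by Voronin \cite{KV92}, Kaczorowski and Kulas \cite{KK07}, Saias and Weingartner \cite{SW09}, Nakamura and Pa\'nkowski \cite{NP16}, and Righetti \cite{R16}. Booker and Thorne \cite{BT14} settled the case of cusp forms of integral weight on $\Gamma_1(N)$: if the $L$-function has no zeros in $\C_1$, then the form is an eigenfunction of the Hecke operators $T_p$, $p\nmid N$. In all of these arguments, zeros are produced by prescribing the values of the individual Euler products.

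No such decomposition is available in half-integral weight. Suppose that $4\mid N$ and $\kappa\in\{\frac32,\frac52,\dots\}$, and let $S_\kappa(N)$ be the space of cusp forms of weight $\kappa$ on $\Gamma_1(N)$. We write
\begin{equation}\label{eq:form}
g(\tau)=\sum_{n\geq1}a_nn^{\frac{\kappa-1}{2}}e^{2\pi in\tau},\qquad L(s,g)=\sum_{n\geq1}\frac{a_n}{n^s},\qquad g\in S_\kappa(N).
\end{equation}
Then $L(s,g)$ is entire and has a functional equation with critical line $\Re s=1/2$. However, the Hecke operators give no relation between the coefficients at different squarefree integers. Yoshida \cite{Y95} found zeros off the critical line numerically for particular forms, and zeros on the line were studied in \cite{MPS17}. To our knowledge, it has remained open whether the Riemann hypothesis can hold for some $g$ that does not come from unary theta series. We will show that it cannot.

Our tool is the lower mean counting function
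$$M_f(\sigma_1,\sigma_2)=\liminf_{T\to\infty}M_f(\sigma_1,\sigma_2,T),$$
where, counting multiplicities,
$$M_f(\sigma_1,\sigma_2,T)=\frac{2\pi}{T}\,\#\{s: f(s)=0,\ \sigma_1<\Re s<\sigma_2,\ 0<\Im s<T\}.$$
We call the strip $\sigma_1<\Re s<\sigma_2$ \emph{almost zero-free} for $f$ if $M_f(\sigma,\sigma_2)=0$ for every $\sigma\in(\sigma_1,\sigma_2)$.

Mean counting functions go back to Jessen and Tornehave \cite{JT45} and Borchsenius and Jessen \cite{BJ48}. Weighted versions were introduced for the study of composition operators by Brevig and Perfekt \cite{BP21} and by Kouroupis and Perfekt \cite{KP22}. We start from an idea in the latter paper \cite[Theorem 4.8]{KP22}: in a half-plane of uniform convergence, the limit in $T$ can be replaced by a count in one fixed window, integrated over the vertical limits $f_\chi$, $\chi\in\T^\infty$. See \cite{A26} for related results without uniform convergence. For $f\in\cC$ we will use the idea in the form
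\begin{equation}\label{eq:average}
M_f(\sigma_1,\sigma_2)\geq\int_{\T^\infty}M_{f_\chi}(\sigma_1,\sigma_2,1)\,dm(\chi),\qquad \frac12<\sigma_1<\sigma_2<\infty.
\end{equation}
Thus a statement about the density of zeros of $f$ yields the complete absence of zeros for almost every $f_\chi$. In Section 3 we extend this conclusion from the polytorus into the polydisc. If $z=(z_p)_p$ is a sequence indexed by the primes, let $z(n)$ be its completely multiplicative extension, and put $f_z(s)=\sum_{n\geq1}a_nz(n)n^{-s}$.

\begin{theorem}\label{thm:polydisc}
Let $f\in\cC$ and $1/2\leq\sigma_1<\sigma_2<\infty$, and suppose that the strip $\sigma_1<\Re s<\sigma_2$ is almost zero-free for $f$. Then there is a finite set of primes $\cE$ such that $f_z$ has no zeros in the strip whenever $z\in\overline{\D}^\infty$ is finitely supported and $|z_p|=1$ for $p\in\cE$.
\end{theorem}

In Section 4 we combine this with an inequality for zero-free functions on polydiscs. The outcome is that the Riemann hypothesis, even in a very weak form, implies an Euler product on average. The average is taken over the almost primes
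$$\cR(Y,A)=\{n\in\N: 1<n\leq Y^A,\ \text{every prime factor of $n$ exceeds $Y$}\}.$$
For fixed $A\geq 2$, the sum of $1/n$ over $\cR(Y,A)$ stays between two positive constants as $Y\to\infty$.

\begin{theorem}\label{thm:euler}
Let $f\in\cC$, and suppose that some strip $1/2<\Re s<\sigma_2$ is almost zero-free for $f$. Then for every integer $A\geq2$ there is a constant $C=C(f,A)$ such that, for all $y\geq2$,
$$\liminf_{Y\to\infty}\ \sum_{p\leq y}\frac1p\ \min_{\beta\in\C}\sum_{n\in\cR(Y,A)}\frac{|a_{pn}-\beta a_n|^2}{n}\leq C.$$
\end{theorem}

Since $\sum_p1/p$ diverges, the theorem says that $a_{pn}$ is nearly proportional to $a_n$ for most $p$. It matters that $n$ is allowed to be an almost prime, because sums over almost primes can be estimated by a sieve. In Section 5 this leads to our main result.

\begin{theorem}\label{thm:half}
Suppose that $g\in S_\kappa(N)$ is not a linear combination of unary theta series. Then for every $w\in\C$ and every $\sigma_2>1/2$ there are $\sigma_1\in(1/2,\sigma_2)$ and $c>0$ such that
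$$\#\{s:L(s,g)=w,\ \sigma_1<\Re s<\sigma_2,\ 0<\Im s<T\}\geq cT$$
for all sufficiently large $T$. In particular, the Riemann hypothesis is false for $L(s,g)$.
\end{theorem}

\begin{remark}
For $\kappa\geq5/2$ the hypothesis only says that $g\neq0$. For $\kappa=3/2$ it cannot be dropped, see Example~\ref{ex:theta}. We do not prove that every substrip of $1/2<\Re s<1$ contains zeros of $L(s,g)$.
\end{remark}

When the coefficients are understood along the primes, we do reach every substrip, and also the half-plane of absolute convergence. In Section 6 we give a general criterion and apply it to the Lerch zeta function
$$L(\lambda,\alpha,s)=\sum_{n\geq0}\frac{e^{2\pi i\lambda n}}{(n+\alpha)^s},\qquad 0<\alpha\leq1.$$
The classical constructions of its zeros \cite{B81,C61,DH36,G79,LG02}, see also \cite{M23}, use either the multiplicative independence of many of the numbers $n+\alpha$ or an expansion in Dirichlet $L$-functions. Neither is available when $\alpha$ is rational and $\lambda$ is irrational. The note \cite{R16b} is an attempt at universality in this case, which as far as we know was not completed.

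\begin{theorem}\label{thm:lerch}
Let $\alpha\in(0,1]$ be rational and let $\lambda$ be irrational. Suppose that $1/2\leq\sigma_1\leq1$, $\sigma_2>\sigma_1$, and $w\in\C$. Then there is $c>0$ such that
$$\#\{s:L(\lambda,\alpha,s)=w,\ \sigma_1<\Re s<\sigma_2,\ 0<\Im s<T\}\geq cT$$
for all sufficiently large $T$.
\end{theorem}

As a by-product, the Hurwitz zeta function with any irrational parameter has zeros with positive frequency in every substrip of the \emph{left} half of the critical strip, see Corollary~\ref{cor:hurwitz}.

\subsection*{Notation}
The letters $p$ and $q$ are reserved for primes. For a set of primes $\cP$, we let $\N_\cP$ be the set of positive integers with all prime factors in $\cP$. Points of $\overline\D^{\cP}$ are extended by zero to the remaining primes. The positive constants $c$ and $C$ may differ between occurrences, and their dependence on parameters is indicated where it matters.

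\section{Background material}

\subsection{Vertical limits}
We write $m$ for the normalized Haar measure on any torus, including the infinite polytorus $\T^\infty$, whose coordinates are indexed by the primes. The functions $\chi\mapsto\chi(n)$ are orthonormal. If $f$ satisfies (i), then it converges absolutely in $\C_1$, and the Rademacher--Menchov theorem shows that $f_\chi$ converges in $\C_{1/2}$ for almost every $\chi\in\T^\infty$, see \cite{B02,HLS97}. By orthogonality and the submean value property,
\begin{equation}\label{eq:sup}
\int_{\T^\infty}\sup_{K}|f_\chi|^2\,dm(\chi)\leq C(K,\theta)\sum_{n\geq1}|a_n|^2n^{-2\theta}
\end{equation}
whenever $\theta>1/2$ and $K\subset\C_\theta$ is compact.

Let $H(\C_{1/2})$ be the space of analytic functions on $\C_{1/2}$, with the topology of locally uniform convergence. The following limit theorem is of a standard type, due to Bagchi \cite{B81}.

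\begin{lemma}\label{lem:limit}
Let $f\in\cC$, and let $t$ be uniformly distributed in $[0,T]$. As $T\to\infty$, the translates $f(\cdot+it)$ converge in distribution to $f_\chi$ in $H(\C_{1/2})$.
\end{lemma}

\begin{proof}
For $f^X(s)=\sum_na_ne^{-n/X}n^{-s}$ the statement follows from the Kronecker--Weyl theorem. Let $K$ be a compact subset of a strip $\theta<\Re s<\theta+1$, where $\theta>1/2$. Mellin inversion gives
$$f^X(s)-f(s)=\frac1{2\pi i}\int_{\Re\xi=\theta}f(\xi)\Gamma(\xi-s)X^{\xi-s}\,d\xi$$
in this strip. By (ii) and Stirling's formula there is therefore an $\eta>0$ such that
$$\sup_{T\geq1}\frac1T\int_0^T\sup_{s\in K}|f^X(s+it)-f(s+it)|\,dt\leq CX^{-\eta}.$$
Moreover, $\sup_K|f^X_\chi-f_\chi|\to0$ in $L^2(\T^\infty)$ as $X\to\infty$, by \eqref{eq:sup}. Every compact subset of $\C_{1/2}$ is a finite union of such sets $K$, so the statement passes from $f^X$ to $f$.
\end{proof}

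\subsection{Inequalities on the polytorus}
We will use Carath\'eodory's inequality: if $\sum_{d\geq1}c_d\xi^d$ has real part at most $\Lambda$ in $\D$, then $|c_d|\leq2\Lambda$ for every $d$. We also need two inequalities whose constants do not depend on the number of variables. The first, due to Bayart \cite{B02}, states that
\begin{equation}\label{eq:hyper}
\norm{P}_r\leq r^{d/2}\norm{P}_1,\qquad r\geq1,
\end{equation}
for every $d$-homogeneous polynomial $P$, with norms taken on the torus. The second is due to Ullrich \cite{U88}. There is an absolute constant $C_0$ such that, for any vectors $x_1,\dots,x_n$ in a complex Hilbert space,
\begin{equation}\label{eq:ullrich}
\int_{\T^n}\log\Big\lVert\sum_j\omega_jx_j\Big\rVert\,dm(\omega)\geq\frac12\log\sum_j\norm{x_j}^2-C_0.
\end{equation}

\begin{lemma}\label{lem:jensen}
Let $\cP$ be finite, and let $\Phi(z)=\sum_{k\in\N_\cP}z(k)x_k$ be analytic near $\overline\D^\cP$, with values in a finite-dimensional Hilbert space.
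\begin{enumerate}[(a)]
\item We have
$$\int_{\T^\cP}\log\norm{\Phi}\,dm\geq\frac12\log\sum_{p\in\cP}\dist(x_p,\C x_1)^2-C_0.$$
\item If $\Phi=z_p^{e}\Psi$ with $\Psi$ analytic, then $\int\log\norm{\Phi}\,dm\geq\int\log\norm{\Psi|_{z_p=0}}\,dm$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of the norm of an analytic function is subharmonic, which gives (b). For (a), let $\Pi$ be the orthogonal projection onto $x_1^\perp$. For fixed $\omega\in\T^\cP$, the function $\xi\mapsto\xi^{-1}\Pi\Phi(\xi\omega)$ is analytic and has the value $\sum_p\omega_p\Pi x_p$ at $0$. Hence
$$\int_\T\log\norm{\Phi(\xi\omega)}\,dm(\xi)\geq\log\Big\lVert\sum_{p\in\cP}\omega_p\Pi x_p\Big\rVert.$$
Now integrate in $\omega$ and apply \eqref{eq:ullrich}.
\end{proof}

\subsection{Cusp forms of half-integral weight}\label{sec:forms}
Our reference is Shimura \cite{S73}. All levels are divisible by $4$, and by the coefficients of a form we mean the normalized coefficients in \eqref{eq:form}. If $u\in S_\kappa(N)$ and $\gamma\in\Gamma_1(N)$ has lower row $(c,d)$, then
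\begin{equation}\label{eq:modular}
u(\gamma\tau)=\Big(\frac cd\Big)(c\tau+d)^\kappa u(\tau),
\end{equation}
where the symbol is the Jacobi symbol when $d>0$. The space $S_\kappa(N)$ is finite-dimensional, and $(\Im\tau)^{\kappa/2}|u(\tau)|$ is bounded on the upper half-plane $\mathbb H$.

Suppose that a bounded function $\phi$ on $\mathbb H$ is invariant under a subgroup $\Gamma$ of finite index in $SL_2(\Z)$. We let $[\phi]$ denote its mean over $\Gamma\backslash\mathbb H$ with respect to the hyperbolic area $\mu$. The mean does not depend on $\Gamma$, and $[\phi\circ\gamma]=[\phi]$ for $\gamma\in SL_2(\mathbb Q)$. We normalize the Petersson product by $\langle u,v\rangle=[(\Im\tau)^\kappa u\overline v]$. Three facts will be needed.

\begin{enumerate}
\item[(F1)] The space $S_\kappa(N)$ is the orthogonal sum of the spaces $S_\kappa(N,\psi)$ of forms on $\Gamma_0(N)$ with character $\psi$. If $(u_n)$ are the coefficients of a form in $S_\kappa(N,\psi)$, then $(u_{pn})$ and $(u_{n/p})$ are the coefficients of forms in $S_\kappa\big(Np,\psi\cdot(\frac{4p}{\cdot})\big)$, see \cite[Section 1]{S73}. Here $u_x=0$ for $x\notin\N$. In particular, deleting the terms with $p\mid n$ gives a form in $S_\kappa(Np^2,\psi)$.

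\item[(F2)] Unary theta series occur in $S_\kappa(N)$ only for $\kappa=3/2$, and their coefficients are supported on numbers $tr^2$ with $t\mid N$. Their orthogonal complement has a basis of eigenforms of the operators $T_{p^2}$, $p\nmid N$, with cuspidal Shimura lifts \cite{C83,S73}. By Deligne's bound \cite{D74}, the coefficients of such an eigenform satisfy
$$c_{p^2n}+\epsilon_p\Big(\frac np\Big)p^{-1/2}c_n+\epsilon_p^2c_{n/p^2}=\lambda_pc_n,\qquad|\epsilon_p|=1,\quad|\lambda_p|\leq2.$$
Consequently,
\begin{equation}\label{eq:hecke}
|c_{p^2n}|\leq3|c_n|+|c_{n/p^2}|,\qquad p\nmid N,\quad n\geq1.
\end{equation}

\item[(F3)] For $g\in S_\kappa(N)$ we have $\sum_{n\leq x}|a_n|^2\leq Cx$. The function $L(s,g)$ is entire and has polynomial growth in vertical strips. Its functional equation has the single gamma factor $\Gamma(s+\frac{\kappa-1}2)$ and relates it to the $L$-function of another form in $S_\kappa(N)$. By Potter's mean value theorem \cite{P40}, these properties imply that its mean square is bounded on each line $\Re s=\sigma>1/2$. Thus $L(\cdot,g)-w\in\cC$ for $g\neq0$ and $w\in\C$.
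\end{enumerate}

\section{Mean counting functions and zero-free polydiscs}

We first adapt the integral representation of \cite{KP22} to the class $\cC$. The ergodic theorem used there is replaced by Lemma~\ref{lem:limit}.

\begin{lemma}\label{lem:average}
The inequality \eqref{eq:average} holds for every $f\in\cC$. If a strip contained in $\C_{1/2}$ is almost zero-free for $f$, then almost every $f_\chi$ has no zeros in it.
\end{lemma}

\begin{proof}
For $h\in H(\C_{1/2})$, let $n(h)$ be the number of zeros of $h$ in the open rectangle $\sigma_1<\Re s<\sigma_2$, $0<\Im s<1$, with the convention $n(0)=0$. By Hurwitz's theorem, $n$ is lower semicontinuous. Lemma~\ref{lem:limit} therefore gives
$$\int_{\T^\infty}n(f_\chi)\,dm(\chi)\leq\liminf_{T\to\infty}\frac1T\int_0^Tn(f(\cdot+it))\,dt.$$
The last integral is at most the number of zeros of $f$ in the strip with $0<\Im s<T+1$. This proves \eqref{eq:average}. For the second statement, cover the strip by countably many rectangles of height $1$, and use that the distribution of $f_\chi$ is invariant under vertical translations.
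\end{proof}

To enter the polydisc we use winding numbers. They play the role of the mean motions in \cite{JT45}, and of the order of a component of the complement of an amoeba in \cite{FPT00}.

\begin{lemma}\label{lem:polydisc}
Let $f\in\cC$, and suppose that almost every $f_\chi$ has no zeros in the strip $S=\{\sigma_1<\Re s<\sigma_2\}$, where $\sigma_1\geq1/2$. Then the conclusion of Theorem~\ref{thm:polydisc} holds.
\end{lemma}

\begin{proof}
For a finite set of primes $\cP$ and $k\in\N_\cP$, put
$$G_k(s,\chi)=\sum_{n}\frac{a_{kn}\chi(n)}{(kn)^{s}},\qquad F_\cP(z,s,\chi)=\sum_{k\in\N_\cP}z(k)G_k(s,\chi),$$
where $n$ runs over the integers with no prime factor in $\cP$. Let $K\subset\C_{1/2}$ be compact. By (i) and \eqref{eq:sup} there are $C,\eta>0$, independent of $\cP$, such that
\begin{equation}\label{eq:Gk}
\int_{\T^\infty}\sup_K|G_k|\,dm\leq Ck^{-\eta}.
\end{equation}
The right-hand side is summable over $\N_\cP$. For almost every $\chi$, the series $F_\cP$ therefore converges locally uniformly on $\overline\D^\cP\times\C_{1/2}$. In $\C_1$ it equals the twist of $f$ by the point with coordinates $z_p$ for $p\in\cP$ and $\chi_p$ for $p\notin\cP$. By the identity theorem, the functions $F_\cP$ are almost surely compatible with each other and with $f_\chi$.

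By Fubini's theorem, for almost every $\chi$ the function $F_\cP(z,\cdot,\chi)$ has no zeros in $S$ for almost every $z\in\T^\cP$. It is never identically zero for $z\in\T^\cP$. Hurwitz's theorem then shows that $F_\cP(\cdot,\cdot,\chi)$ has no zeros at all on the connected set $\T^\cP\times S$.

It follows that the winding number $\nu_p$ of $F_\cP$ in the variable $z_p$ depends neither on $s$ nor on the other coordinates in $\cP$. Since $\cP\ni p$ is arbitrary, $\nu_p$ is almost surely constant, by Kolmogorov's zero-one law. Fix $s\in S$. By \eqref{eq:Gk},
$$\int_{\T^\infty}\sup_{|z_p|=1}|F_{\{p\}}(z_p,s,\chi)-f_\chi(s)|\,dm(\chi)\leq Cp^{-\eta}.$$
Since $f_\chi(s)\neq0$ almost surely, for all large $p$ the supremum is less than $|f_\chi(s)|$ on a set of positive measure. Hence $\nu_p=0$ for all large $p$.

Choose $n_0$ with $a_{n_0}\neq0$, and let $\cE$ consist of the prime divisors of $n_0$ and the primes with $\nu_p\neq0$. Let $z$ be as in Theorem~\ref{thm:polydisc}, and let $\cP=\{p\leq y\}$ contain its support. Define an analytic disc through $z$ by
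$$\phi_p(\xi)=\frac{\xi+z_p}{1+\overline{z_p}\xi}\quad\text{if }|z_p|<1,\qquad\phi_p(\xi)=z_p\quad\text{if }|z_p|=1.$$
It maps $\T$ into $\T^\cP$. The winding number of $\xi\mapsto F_\cP(\phi(\xi),s,\chi)$ is the sum of $\nu_p$ over the $p\in\cP$ with $|z_p|<1$, which is zero. By the argument principle, $F_\cP(z,\cdot,\chi)$ has no zeros in $S$ for almost every $\chi$.

Finally, the argument for \eqref{eq:Gk} also gives
$$\int_{\T^\infty}\sup_K|F_\cP(z,\cdot,\chi)-f_z|\,dm(\chi)\leq C\sum_{k\geq1}|z(k)|\max(k,y)^{-\eta},$$
and this tends to $0$ as $y\to\infty$. Thus $f_z$ is a locally uniform limit of functions without zeros in $S$. It is not identically zero, because $a_{n_0}z(n_0)\neq0$. Another application of Hurwitz's theorem completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:polydisc}}]
Combine Lemma~\ref{lem:average} and Lemma~\ref{lem:polydisc}.
\end{proof}

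If $\cP$ is finite and $\sigma>1/2$, then (i) shows that $z\mapsto f_z(\sigma)$ is analytic near $\overline\D^\cP$. We will need the following consequence for the associated Jessen functions.

\begin{corollary}\label{cor:jessen}
In the situation of Theorem~\ref{thm:polydisc}, the function
$$\mathcal J(\sigma)=\int_{\T^\cP}\log|f_\omega(\sigma)|\,dm(\omega),\qquad\sigma_1<\sigma<\sigma_2,$$
is the same for all finite sets $\cP\supset\cE$. It is affine, and hence bounded.
\end{corollary}

\begin{proof}
The integrand is pluriharmonic in the variables outside $\cE$, so we may take $\cP=\cE$. Then
$$\mathcal J'(\sigma)=-\Re\sum_{p\in\cE}\log p\int_{\T^\cE}\frac{\omega_p\,\partial_{\omega_p}f_\omega(\sigma)}{f_\omega(\sigma)}\,dm(\omega).$$
Each integral is a winding number and therefore does not depend on $\sigma$.
\end{proof}

\section{Multiplicativity on average}

\subsection{Zero-free functions on the polydisc}
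Consider a function $F$ of $J$ groups of variables, with $F(0)=1$. If $F$ is a product over the groups, then $\log\norm F_2$ is the sum of the corresponding quantities for the factors. We show that a weak form of this relation survives when $F$ is merely zero-free. The proof uses Riesz products, as in the classical theory of Sidon sets.

\begin{lemma}\label{lem:key}
Let $F$ be analytic and zero-free near a closed unit polydisc, with $F(0)=1$. Divide the variables into $J$ groups. Let $P_j$ be the Taylor polynomial of degree $A$ of the function obtained from $F$ by setting all variables outside the $j$th group equal to zero. Then
$$\sum_{j=1}^J\log\norm{P_j}_2\leq C(A)\big(J+\log\norm F_2\big).$$
\end{lemma}

\begin{proof}
Let $h=\log F=\sum_{d\geq1}h_d$ be the expansion in homogeneous polynomials, and let $h_{j,d}$ be the restriction of $h_d$ to the $j$th group. Fix $d$, and define $\phi_j=\sgn\Re h_{j,d}$ on the torus. Rotating all variables by $e^{i\pi/d}$ changes the sign of $\phi_j$. Thus the $\phi_j$ are independent and have mean zero. For $-1\leq t\leq1$, the product
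$$R_t=\prod_{j=1}^J(1+t\phi_j)$$
is therefore a probability density, and $R_t\leq2^J$. For $|\xi|<1$, Jensen's inequality gives
$$\Re\int h(\xi z)R_t(z)\,dm(z)\leq\frac12\log\int|F(\xi z)|^2R_t(z)\,dm(z)\leq J+\log\norm F_2=:\Lambda.$$
By Carath\'eodory's inequality in the variable $\xi$, the polynomial
$$\Psi(t)=\Re\int h_dR_t\,dm$$
satisfies $|\Psi|\leq2\Lambda$ on $[-1,1]$. A monomial of $h_d$ involves at most $d$ of the groups, so $\deg\Psi\leq d$. Bernstein's inequality now yields $|\Psi'(0)|\leq2d\Lambda$.

On the other hand, integrating $h_d$ over a group of variables amounts to setting them equal to zero. Hence
$$\Psi'(0)=\sum_{j=1}^J\int|\Re h_{j,d}|\,dm=\frac2\pi\sum_{j=1}^J\norm{h_{j,d}}_1,$$
where the last step uses rotation invariance. We have proved that
\begin{equation}\label{eq:hjd}
\sum_{j=1}^J\norm{h_{j,d}}_1\leq\pi d\Lambda.
\end{equation}

Expanding $F=e^h$, we see that $P_j$ is a fixed polynomial of degree $A$ in $h_{j,1},\dots,h_{j,A}$. By H\"older's inequality and \eqref{eq:hyper},
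$$\norm{P_j}_2\leq C(A)\Big(1+\sum_{d=1}^A\norm{h_{j,d}}_1\Big)^A.$$
Take logarithms, use $\log(1+x)\leq x$, and sum over $j$ with the help of \eqref{eq:hjd}.
\end{proof}

\begin{example}
The absence of zeros is essential. For $F=1+K(z_1+\dots+z_J)$, the left-hand side is at least $J\log K$, whereas $\log\norm F_2=\frac12\log(1+K^2J)$.
\end{example}

\subsection{Sums over almost primes}
Fix an integer $A\geq2$. To a Dirichlet series $f$ we associate the vectors
$$v_k(Y)=\big(a_{kn}n^{-1/2}\big)_{n\in\cR(Y,A)}\in\ell^2(\cR(Y,A)),\qquad k\geq1.$$
The point of the next result is that the constant does not depend on $\cP$.

\begin{proposition}\label{prop:main}
Let $f\in\cC$, suppose that the strip $1/2<\Re s<\sigma_2$ is almost zero-free for $f$, and let $\cE$ be given by Theorem~\ref{thm:polydisc}. There is a constant $C=C(f,A)$ with the following property. For every finite set $\cP\supset\cE$, we have
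\begin{equation}\label{eq:main}
\int_{\T^\cP}\log\Big\lVert\sum_{k\in\N_\cP}\frac{\omega(k)}{k^{\sigma}}\,v_k(Y)\Big\rVert\,dm(\omega)\leq C
\end{equation}
along a sequence of pairs $(Y,\sigma)$ with $Y\to\infty$ and $\sigma\to\frac12^+$.
\end{proposition}

\begin{proof}
Let $Y_j=2^{A^j}$. For an integer $J$, put
$$X=Y_{2J+1},\qquad\sigma=\frac12+\frac1{\log X}.$$
We take $J$ so large that $Y_J>\max\cP$ and $\sigma<\sigma_2$. Consider the $J$ groups of variables
$$\{z_p:Y_j<p\leq Y_{j+1}\},\qquad J<j\leq2J.$$
For $\omega\in\T^\cP$, let
$$F^\omega(z)=\frac{f_{(\omega,z)}(\sigma)}{f_\omega(\sigma)}.$$
By Theorem~\ref{thm:polydisc}, $F^\omega$ satisfies the hypotheses of Lemma~\ref{lem:key}. Let $P_j^\omega$ be the corresponding Taylor polynomials. By Jensen's inequality, (i), and Corollary~\ref{cor:jessen},
$$\int_{\T^\cP}\log\norm{F^\omega}_2\,dm(\omega)\leq\frac12\log\sum_{n\geq1}\frac{|a_n|^2}{n^{2\sigma}}-\mathcal J(\sigma)\leq C(f)\log\log X\leq C(f,A)J.$$
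Integrating the inequality of Lemma~\ref{lem:key} in $\omega$, we find an index $j\in(J,2J]$ such that
\begin{equation}\label{eq:goodj}
\int_{\T^\cP}\log\norm{P_j^\omega}_2\,dm(\omega)\leq C(f,A).
\end{equation}

Every $n\in\cR(Y_j,A)$ is a product of at most $A$ primes, all from the $j$th group. The coefficient of $z(n)$ in $P_j^\omega$ is
$$\frac{n^{-\sigma}}{f_\omega(\sigma)}\sum_{k\in\N_\cP}\frac{a_{kn}\omega(k)}{k^\sigma},$$
and $n^{-\sigma}\geq e^{-1}n^{-1/2}$ since $n\leq X$. By Parseval's identity,
$$\Big\lVert\sum_{k\in\N_\cP}\frac{\omega(k)}{k^\sigma}\,v_k(Y_j)\Big\rVert\leq e\,|f_\omega(\sigma)|\norm{P_j^\omega}_2.$$
Now \eqref{eq:goodj} and Corollary~\ref{cor:jessen} give \eqref{eq:main} with $Y=Y_j$. Let $J\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:euler}}]
Take $\cP=\cE\cup\{p\leq y\}$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:jensen}(a),
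$$\sum_{p\leq y}p^{-2\sigma}\dist\big(v_p(Y),\C v_1(Y)\big)^2\leq C(f,A)$$
along a sequence with $Y\to\infty$ and $\sigma\to1/2$. This implies the stated inequality.
\end{proof}

\section{$L$-functions of half-integral weight}

We now show that, in half-integral weight, $a_{pn}$ is far from proportional to $a_n$ on the almost primes. The orthogonality behind this was exploited by Duke and Iwaniec \cite{DI90} in their work on bilinear forms. A sieve was applied to the closely related central values of quadratic twists by Hoffstein and Luo \cite{HL97}. We need a lower bound whose constants are independent of the level, and we give a direct proof.

\subsection{A Rankin--Selberg estimate}

\begin{lemma}\label{lem:unfold}
Let $Q\geq4$, and let $\phi$ be bounded, measurable, and invariant under $\Gamma_1(Q)$. Then, for $x\geq1$ and with an absolute implied constant,
$$\int_{\{0\leq\Re\tau<1,\ \Im\tau\geq1/x\}}\phi\,d\mu=[\phi]\,x+O\big(\norm\phi_\infty Q^2x^{2/3}\big).$$
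\end{lemma}

\begin{proof}
By unfolding, the left-hand side equals $\int_{\Gamma_1(Q)\backslash\mathbb H}\phi E_x\,d\mu$. Here $E_x(\tau)$ is the number of coprime pairs $(c,d)\equiv(0,1)\pmod Q$ with $|c\tau+d|^2\leq x\Im\tau$.

Let $\tau_0$ be a point of the standard fundamental domain that is $SL_2(\Z)$-equivalent to $\tau$, and let $y_0=\Im\tau_0$. The lattice $\mathcal L=y_0^{-1/2}(\Z\tau_0+\Z)$ has covolume $1$, and its shortest vector has length $y_0^{-1/2}$. The function $E_x(\tau)$ counts the primitive vectors of length at most $\sqrt x$ in a fixed class of order $Q$ in $\mathcal L/Q\mathcal L$.

Counting along horizontal rows, we see that a translate of $Q\mathcal L$ has $\pi R^2/Q^2+O(1+R\sqrt{y_0})$ points in a disc of radius $R$. We detect primitivity by M\"obius inversion over the integers $r\leq\sqrt{xy_0}$ coprime to $Q$, taking $R=\sqrt x/r$. This gives
$$E_x(\tau)=c_Qx+O\big((xy_0)^{2/3}\big),$$
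where $c_Q$ depends only on $Q$. The function $y_0^{2/3}$ is integrable over the standard fundamental domain, and $\Gamma_1(Q)$ has index at most $Q^2$. Hence $E_x-c_Qx$ has norm $O(Q^2x^{2/3})$ in $L^1(\Gamma_1(Q)\backslash\mathbb H)$. The choice $\phi=1$ shows that $c_Q\,\mu(\Gamma_1(Q)\backslash\mathbb H)=1$.
\end{proof}

Let
$$W(t)=\int_t^\infty v^{\kappa-2}e^{-4\pi v}\,dv,\qquad t\geq0.$$
Since $\kappa\geq3/2$, we have $0<W(t)\leq C(\kappa)e^{-t}$.

\begin{lemma}\label{lem:RS}
Let $u\in S_\kappa(Q)$ have coefficients $u_n$, and let $d$ be squarefree and coprime to $Q$. Then, for $x\geq1$,
$$\Big|\sum_{d\mid n}|u_n|^2W\Big(\frac nx\Big)-\frac{\norm u^2x}{d}\Big|\leq C(\kappa,Q)\norm u^2d^4x^{2/3}.$$
\end{lemma}

\begin{proof}
Write $T_ru(\tau)=u(\tau+r)$. The function $\tilde u=d^{-1}\sum_{j\bmod d}T_{j/d}u$ consists of the terms of $u$ with $d\mid n$, and it belongs to $S_\kappa(Qd^2)$ by (F1). Moreover,
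$$\sup_{\mathbb H}\,(\Im\tau)^\kappa|\tilde u|^2\leq\sup_{\mathbb H}\,(\Im\tau)^\kappa|u|^2\leq C(\kappa,Q)\norm u^2.$$
Lemma~\ref{lem:unfold}, applied to $\phi=(\Im\tau)^\kappa|\tilde u|^2$, gives the claimed estimate with $\norm{\tilde u}^2$ in place of $\norm u^2/d$.

Rational translations preserve the Petersson product, and $\tilde u$ has period $1/d$. Therefore
\begin{equation}\label{eq:tilde}
\norm{\tilde u}^2=\langle\tilde u,u\rangle=\frac1d\sum_{e\mid d}\ \sum_{\substack{j\bmod e\\(j,e)=1}}\langle T_{j/e}u,u\rangle.
\end{equation}
Fix $e>1$ and $j$. Choose a positive multiple $b$ of $Q$ such that $j(1+b)\equiv-1\pmod e$. The matrices
$$\gamma=\begin{pmatrix}1&0\\eb&1\end{pmatrix},\qquad\gamma'=\begin{pmatrix}1+jb&(1+j+jb)/e\\eb&1+b\end{pmatrix}$$
belong to $\Gamma_1(Q)$, and $\gamma\tau+j/e=\gamma'(\tau-1/e)$. Since $1+b\equiv1\pmod4$, quadratic reciprocity gives
$$\Big(\frac{eb}{1+b}\Big)=\Big(\frac{1+b}{e}\Big)=\Big(\frac{-j}{e}\Big).$$
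By \eqref{eq:modular},
$$u(\gamma\tau)=(eb\tau+1)^\kappa u(\tau),\qquad T_{j/e}u(\gamma\tau)=\Big(\frac{-j}e\Big)(eb\tau+1)^\kappa\,T_{-1/e}u(\tau).$$
It follows that $\langle T_{j/e}u,u\rangle=\big(\frac{-j}e\big)\langle T_{-1/e}u,u\rangle$. The Jacobi symbol modulo $e$ is non-principal, as $e>1$ is odd and squarefree. Thus only $e=1$ contributes to \eqref{eq:tilde}, and $\norm{\tilde u}^2=\norm u^2/d$.
\end{proof}

\subsection{Sifted coefficients}
We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK04} in the following form. There is an absolute integer $s_0$ such that, for every $Y\geq 2$ and every set $\mathcal Q$ of primes not exceeding $Y$, there are real weights $|\rho_d|\leq1$ with these properties:
\begin{itemize}
\item they are supported on the squarefree $d\in\N_{\mathcal Q}$ with $d\leq Y^{s_0}$;
\item $\sum_{d\mid n}\rho_d$ is at most $1$, and at most $0$ if $n$ has a prime factor in $\mathcal Q$;
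\item $\sum_d\rho_d/d\geq\frac12\prod_{q\in\mathcal Q}(1-1/q)$.
\end{itemize}
For the rest of the section we fix $A=20s_0+2$.

\begin{lemma}\label{lem:sieve}
There is $c(\kappa)>0$ with the following property. If $Y\geq Y_0(\kappa,Q)$, and if the coefficients of $u\in S_\kappa(Q)$ are supported on the integers coprime to $Q$, then
$$\sum_{n\in\cR(Y,A)}\frac{|u_n|^2}n\geq c(\kappa)\norm u^2.$$
\end{lemma}

\begin{proof}
We may assume that $\norm u=1$. Let $Y^{A-2}\leq x\leq Y^{A-1}$, and sift the sequence $|u_n|^2W(n/x)$ by the primes $q\leq Y$ that do not divide $Q$. The weights are supported on $d\leq x^{1/20}$, so the errors in Lemma~\ref{lem:RS} add up to at most $C(\kappa,Q)x^{11/12}$. By Mertens' theorem, the main term is at least $cx/\log Y$, where $c$ is absolute.

Since $|u_n|^2\leq C(\kappa,Q)n$ and $W$ decays exponentially, the terms with $n=1$ or $n>Y^A$ contribute at most $C(\kappa,Q)$. For large $Y$ we thus have
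$$\sum_{n\in\cR(Y,A)}|u_n|^2W\Big(\frac nx\Big)\geq\frac{cx}{2\log Y}.$$
Integrate against $dx/x^2$ over $[Y^{A-2},Y^{A-1}]$, and use that
\begin{equation*}
\int_0^\infty W\Big(\frac nx\Big)\frac{dx}{x^2}=\frac1n\int_0^\infty W(t)\,dt.\qedhere
\end{equation*}
\end{proof}

Let $\cR^*(Y)$ be the set of non-squares in $\cR(Y,A)$. The next lemma is where theta series have to be excluded.

\begin{lemma}\label{lem:defect}
Let $g'\in S_\kappa(N)$ be orthogonal to the unary theta series, with coefficients $a_n'$. Suppose that all prime factors of $k_0$ divide $N$. Put $b_n=a'_{k_0n}$ if $(n,N)=1$ and $b_n=0$ otherwise, and assume that not all $b_n$ vanish. Then there are $c>0$ and $p_0>N$ such that, for $p\geq p_0$ and $Y\geq Y_0(p)$,
$$\min_{\beta\in\C}\sum_{n\in\cR^*(Y)}\frac{|b_{pn}-\beta b_n|^2}n\geq c.$$
\end{lemma}

\begin{proof}
By (F1), the $b_n$ are the coefficients of a non-zero form $h\in S_\kappa(N_1)$, where $N_1$ has the same prime factors as $N$. For $p\nmid N$, let $u$ and $\tilde u$ have the coefficients $b_{pn}$ and $b_n$, respectively, when $p\nmid n$, and zero coefficients when $p\mid n$. Both forms belong to $S_\kappa(N_1p^3)$. By (F1), the characters occurring in $u$ have conductors divisible by $p$, while those occurring in $\tilde u$ do not. Hence $\langle u,\tilde u\rangle=0$.

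Expanding $g'$ in eigenforms and applying \eqref{eq:hecke}, we find that $\sum_{n\leq x}|b_{p^2n}|^2\leq Cx$ for all $x>0$, with $C$ independent of $p$. We apply Lemma~\ref{lem:RS} to $u$ with $d=1$ and to $h$ with $d=p$. This gives
$$\norm u^2=\lim_{x\to\infty}\frac1x\Big(\sum_{p\mid n}|b_n|^2W\Big(\frac n{px}\Big)-\sum_{n\geq1}|b_{p^2n}|^2W\Big(\frac{pn}x\Big)\Big)\geq\norm h^2-\frac Cp.$$
In the same way, $\norm{\tilde u}^2=(1-1/p)\norm h^2$. For large $p$ it follows that
$$\norm{u-\beta\tilde u}^2\geq\tfrac12(1+|\beta|^2)\norm h^2,\qquad\beta\in\C.$$
By Lemma~\ref{lem:sieve}, for $Y\geq Y_0(p)$ and all $\beta$,
$$\sum_{n\in\cR(Y,A)}\frac{|b_{pn}-\beta b_n|^2}n\geq\frac{c(\kappa)}2(1+|\beta|^2)\norm h^2.$$

It remains to discard the squares. If $r^2\in\cR(Y,A)$, then $r>Y$, and $r$ is a product of at most $A$ primes. For large $Y$ none of them divides $Np$. Iterating \eqref{eq:hecke}, we obtain $|b_{pr^2}|+|b_{r^2}|\leq C(p)$. The squares therefore contribute at most $C(p)(1+|\beta|^2)/Y$, which is negligible for large $Y$.
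\end{proof}

\subsection{Zeros off the critical line}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:half}}]
By (F3), $f=L(\cdot,g)-w$ belongs to $\cC$. If the theorem fails, then the strip $1/2<\Re s<\sigma_2$ is almost zero-free for $f$, and Proposition~\ref{prop:main} applies.

Let $g'\neq0$ be the component of $g$ orthogonal to the unary theta series, and let $\mathcal N$ be the set of prime divisors of $N$. Consider the $k\in\N_{\mathcal N}$ such that $a'_{kn}\neq0$ for some $n$ coprime to $N$. Among these, let $k_0$ be the one whose vector of exponents is lexicographically smallest. Define $b_n$, $c$, and $p_0$ as in Lemma~\ref{lem:defect}.

Fix $y>p_0$, and let $\cP=\cE\cup\{p\leq y\}$, so that $\mathcal N\subset\cP$. Let $(Y,\sigma)$ satisfy \eqref{eq:main}, with $Y$ large and $\sigma<1$. The inequality remains true if we restrict the vectors $v_k(Y)$ to $\cR^*(Y)$. For $k\in\N_\cP$ and $n\in\cR^*(Y)$, the number $kn$ is greater than $1$ and is not of the form $tr^2$ with $t\mid N$. By (F2), the restricted vectors are therefore
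$$v_k^*=\big(a'_{kn}n^{-1/2}\big)_{n\in\cR^*(Y)}.$$

By the choice of $k_0$, we can apply Lemma~\ref{lem:jensen}(b) to the primes of $\mathcal N$ one after another, extracting the coefficient of $\omega(k_0)$. With $\cP'=\cP\setminus\mathcal N$, we obtain
$$\int_{\T^{\cP'}}\log\Big\lVert\sum_{l\in\N_{\cP'}}\frac{\omega(l)}{(k_0l)^\sigma}\,v^*_{k_0l}\Big\rVert\,dm(\omega)\leq C(f,A).$$
Here $v^*_{k_0l}=(b_{ln}n^{-1/2})_{n\in\cR^*(Y)}$. Lemma~\ref{lem:defect} and Lemma~\ref{lem:jensen}(a) now give
$$c\sum_{p_0\leq p\leq y}p^{-2\sigma}\leq\sum_{p\in\cP'}p^{-2\sigma}\dist\big(v^*_{k_0p},\C v^*_{k_0}\big)^2\leq C,$$
where $c$ and $C$ do not depend on $y$, $Y$, or $\sigma$. Letting $Y\to\infty$ and $\sigma\to1/2$ along the sequence of Proposition~\ref{prop:main}, we conclude that $\sum_{p_0\leq p\leq y}1/p\leq C/c$. This is false for large $y$.
\end{proof}

\begin{example}\label{ex:theta}
Let $\psi$ be an odd primitive character. The theta series $g(\tau)=\sum_{r\geq1}\psi(r)\,r\,e^{2\pi ir^2\tau}$ is a cusp form of weight $3/2$, and $L(s,g)=L(2s-\frac12,\psi)$. By the Bohr--Landau theorem, this function has $o(T)$ zeros up to height $T$ in each half-plane $\C_\sigma$, $\sigma>1/2$. So the conclusion of Theorem~\ref{thm:half} fails for $g$ and $w=0$.
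\end{example}

\section{The Lerch zeta function}

The following criterion asks that the sequence $(a_q)$ cannot be approximated, on average over the primes, by linear combinations of the sequences $(a_{kq})$, $k\geq2$.

\begin{theorem}\label{thm:primes}
Let $f\in\cC$ have bounded coefficients. Suppose that there is $\delta>0$ such that
\begin{equation}\label{eq:primes}
\limsup_{X\to\infty}\frac1{\log\log X}\sum_{q\leq X}\frac1q\Big|\sum_{k\geq1}x_ka_{kq}\Big|\geq\delta
\end{equation}
for every $(x_k)\in\ell^1$ with $x_1=1$. If $1/2\leq\sigma_1\leq1$ and $\sigma_2>\sigma_1$, then $f_\chi$ has a zero in the strip $\sigma_1<\Re s<\sigma_2$ for a set of $\chi$ of positive measure. In particular, this strip is not almost zero-free for $f$.
\end{theorem}

\begin{proof}
Assume the contrary, and let $\cE$ be given by Lemma~\ref{lem:polydisc}. Since the coefficients are bounded, $f_z(\sigma_1)$ converges absolutely for every finitely supported $z\in\overline\D^\infty$. Some $a_k$ with $k\in\N_\cE$ is non-zero, so we can fix $\omega\in\T^\cE$ with $f_\omega(\sigma_1)\neq0$. Let $\mathcal Z$ be the set of finitely supported $z$ that agree with $\omega$ on $\cE$ and satisfy $|z_p|<1$ elsewhere. Letting $\sigma\to\sigma_1^+$ and applying Hurwitz's theorem in the variables $z_p$, we see that
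$$f_z(\sigma_1)\neq0,\qquad z\in\mathcal Z.$$

Fix $z\in\mathcal Z$, supported on the primes $p\leq y$. For $y<q\leq X$, let
$$D_q=\sum_{k\geq1}a_{kq}z(k)k^{-\sigma_1},$$
and choose $\epsilon_q\in\T$ with $\epsilon_qD_q=|D_q|$. For $\xi\in\D$, define $z^\xi\in\mathcal Z$ by adjoining to $z$ the coordinates $\xi\epsilon_qq^{\sigma_1-1}$, $y<q\leq X$. The function $G(\xi)=f_{z^\xi}(\sigma_1)$ has no zeros in $\D$, and
$$G'(0)=\sum_{y<q\leq X}\frac{|D_q|}q,\qquad|G(\xi)|\leq C(z)\prod_{q\leq X}\Big(1-\frac1q\Big)^{-1}\leq C(z)\log X.$$
Carath\'eodory's inequality for $\log(G/G(0))$ gives
$$G'(0)\leq2|f_z(\sigma_1)|\big(\log\log X+C(z)\big).$$
By \eqref{eq:primes}, it follows that $|f_z(\sigma_1)|\geq\delta/2$.

This lower bound holds at every point of $\mathcal Z$, and in particular at the points $z^\xi$. Cauchy's estimate for $1/G$ therefore shows that $G'(0)\leq2|f_z(\sigma_1)|^2/\delta$ for every $X$, which contradicts \eqref{eq:primes}. The last statement follows from Lemma~\ref{lem:average}.
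\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:lerch}}]
Write $\alpha=b/r$ in lowest terms, and put $\theta=\lambda/r$. Then
$$L(\lambda,\alpha,s)-w=r^se^{-2\pi i\theta b}f(s),\qquad f(s)=\sum_{n\equiv b\ (\mathrm{mod}\ r)}\frac{e^{2\pi i\theta n}}{n^s}-\frac{we^{2\pi i\theta b}}{r^s}.$$
For non-integral $\lambda$ the Lerch zeta function is entire, has polynomial growth in vertical strips, and has bounded mean square on each line $\Re s=\sigma>1/2$, see \cite[Chapters 2 and 3]{LG02}. Thus $f\in\cC$.

Let $(x_k)\in\ell^1$ with $x_1=1$. For a prime $q>r$ with $q\equiv b\pmod r$, we have
$$e^{-2\pi i\theta q}\sum_{k\geq1}x_ka_{kq}=1+\sum_{\substack{k\geq2\\k\equiv1\ (\mathrm{mod}\ r)}}x_ke^{2\pi i(k-1)\theta q}.$$
By Vinogradov's theorem \cite{IK04}, $\sum_{q\leq X}e^{2\pi i\vartheta q}=o(X/\log X)$ for every irrational $\vartheta$. The same holds with the restriction $q\equiv b\pmod r$, which can be detected by additive characters. Partial summation and dominated convergence now give \eqref{eq:primes} with $\delta=1/r$. Apply Theorem~\ref{thm:primes}.
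\end{proof}

We close with the consequence for the Hurwitz zeta function $\zeta(s,\alpha)=L(0,\alpha,s)$.

\begin{corollary}\label{cor:hurwitz}
Let $\alpha\in(0,1)$ be irrational, and suppose that $0\leq\sigma_2\leq1/2$ and $\sigma_1<\sigma_2$. Then there is $c>0$ such that, for all large $T$, the function $\zeta(s,\alpha)$ has at least $cT$ zeros with $\sigma_1<\Re s<\sigma_2$ and $|\Im s|<T$.
\end{corollary}

\begin{proof}
Let $f_\pm(s)=\sum_{n\geq1}e^{\pm2\pi i\alpha n}n^{-s}$. Hurwitz's formula reads
$$\zeta(1-s,\alpha)=\frac{\Gamma(s)e^{-\pi is/2}}{(2\pi)^s}\,h(s),\qquad h(s)=f_+(s)+e^{\pi is}f_-(s).$$
The second term of $h$ tends to zero as $\Im s\to+\infty$, uniformly in vertical strips. Hence the translates of $h$ have the same limit distribution as those of $f_+$. The proof of Lemma~\ref{lem:average} then gives \eqref{eq:average} with $h$ on the left and $f_+$ on the right. We have just seen that $f_+$ satisfies \eqref{eq:primes}. By Theorem~\ref{thm:primes}, the right-hand side is therefore positive for some substrip of $1-\sigma_2<\Re s<1-\sigma_1$.
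\end{proof}

\begin{thebibliography}{99}

\bibitem{A26} V. Andersson, \emph{The Littlewood--Paley formula and mean counting function for vertical limits of Dirichlet series}, arXiv:2606.20293.

\bibitem{B81} B. Bagchi, \emph{The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series}, Ph.D. thesis, Indian Statistical Institute, 1981.

\bibitem{B02} F. Bayart, \emph{Hardy spaces of Dirichlet series and their composition operators}, Monatsh. Math. \textbf{136} (2002), 203--236.

\bibitem{BT14} A. R. Booker and F. Thorne, \emph{Zeros of $L$-functions outside the critical strip}, Algebra Number Theory \textbf{8} (2014), 2027--2042.

\bibitem{BJ48} V. Borchsenius and B. Jessen, \emph{Mean motions and values of the Riemann zeta function}, Acta Math. \textbf{80} (1948), 97--166.

\bibitem{BP21} O. F. Brevig and K.-M. Perfekt, \emph{A mean counting function for Dirichlet series and compact composition operators}, Adv. Math. \textbf{385} (2021), 107775.

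\bibitem{C61} J. W. S. Cassels, \emph{Footnote to a note of Davenport and Heilbronn}, J. London Math. Soc. \textbf{36} (1961), 177--184.

\bibitem{C83} B. A. Cipra, \emph{On the Niwa--Shintani theta-kernel lifting of modular forms}, Nagoya Math. J. \textbf{91} (1983), 49--117.

\bibitem{DH36} H. Davenport and H. Heilbronn, \emph{On the zeros of certain Dirichlet series I, II}, J. London Math. Soc. \textbf{11} (1936), 181--185, 307--312.

\bibitem{D74} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{43} (1974), 273--307.

\bibitem{DI90} W. Duke and H. Iwaniec, \emph{Bilinear forms in the Fourier coefficients of half-integral weight cusp forms and sums over primes}, Math. Ann. \textbf{286} (1990), 783--802.

\bibitem{FPT00} M. Forsberg, M. Passare, and A. Tsikh, \emph{Laurent determinants and arrangements of hyperplane amoebas}, Adv. Math. \textbf{151} (2000), 45--70.

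\bibitem{G79} S. M. Gonek, \emph{Analytic properties of zeta and $L$-functions}, Ph.D. thesis, University of Michigan, 1979.

\bibitem{HLS97} H. Hedenmalm, P. Lindqvist, and K. Seip, \emph{A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$}, Duke Math. J. \textbf{86} (1997), 1--37.

\bibitem{HL97} J. Hoffstein and W. Luo, \emph{Nonvanishing of $L$-series and the combinatorial sieve}, Math. Res. Lett. \textbf{4} (1997), 435--444.

\bibitem{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ., vol. 53, 2004.

\bibitem{JT45} B. Jessen and H. Tornehave, \emph{Mean motions and zeros of almost periodic functions}, Acta Math. \textbf{77} (1945), 137--279.

\bibitem{KK07} J. Kaczorowski and M. Kulas, \emph{On the non-trivial zeros off the critical line for $L$-functions from the extended Selberg class}, Monatsh. Math. \textbf{150} (2007), 217--232.

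\bibitem{KV92} A. A. Karatsuba and S. M. Voronin, \emph{The Riemann zeta-function}, de Gruyter, 1992.

\bibitem{KP22} A. Kouroupis and K.-M. Perfekt, \emph{Composition operators on weighted Hilbert spaces of Dirichlet series}, arXiv:2204.11566.

\bibitem{LG02} A. Laurin\v{c}ikas and R. Garunk\v{s}tis, \emph{The Lerch zeta-function}, Kluwer, 2002.

\bibitem{MPS17} J. Meher, S. Pujahari, and K. Srinivas, \emph{Zeros of $L$-functions attached to modular forms of half-integral weight}, Bull. Lond. Math. Soc. \textbf{49} (2017), 926--936.

\bibitem{M23} M. Mine, \emph{New developments toward the Gonek Conjecture on the Hurwitz zeta-function}, arXiv:2305.01262.

\bibitem{NP16} T. Nakamura and \L. Pa\'nkowski, \emph{On complex zeros off the critical line for non-monomial polynomial of zeta-functions}, Math. Z. \textbf{284} (2016), 23--39.

\bibitem{P40} H. S. A. Potter, \emph{The mean values of certain Dirichlet series, I}, Proc. London Math. Soc. (2) \textbf{46} (1940), 467--478.

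\bibitem{R16} M. Righetti, \emph{Zeros of combinations of Euler products for $\sigma>1$}, Monatsh. Math. \textbf{180} (2016), 337--356.

\bibitem{R16b} M. Righetti, \emph{A note on the universality of Hurwitz--Lerch zeta functions}, arXiv:1612.00726.

\bibitem{SW09} E. Saias and A. Weingartner, \emph{Zeros of Dirichlet series with periodic coefficients}, Acta Arith. \textbf{140} (2009), 335--344.

\bibitem{S73} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973), 440--481.

\bibitem{U88} D. C. Ullrich, \emph{An extension of the Kahane--Khinchine inequality in a Banach space}, Israel J. Math. \textbf{62} (1988), 56--62.

\bibitem{Y95} H. Yoshida, \emph{On calculations of zeros of various $L$-functions}, J. Math. Kyoto Univ. \textbf{35} (1995), 663--696.

\end{thebibliography}

\end{document}
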